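\documentclass[conference,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pos}{\textnormal{\textsf{Pos}}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\fw}[1]{|#1|_{\rightarrow}}
\newcommand{\bw}[1]{|#1|_{\leftarrow}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Fast-Forwarding Random Walks on\\ Arbitrary Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that random walks on finite groups can be \emph{fast-forwarded}.
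Given generators of a group $G$ and a number $T$ in binary, our algorithm samples the position of the walk after $T$ steps, up to total variation error $\eps$.
The number of multiplications is polynomial in $\log|G|$, $\log T$, $1/\eps$ and the number of generators.
The group need not be abelian, the generators need not be closed under inverses, and no spectral gap is assumed.
The algorithm keeps a list of group elements and repeatedly multiplies it by a shuffled copy of itself.
The same data structure reports the positions of one walk at polynomially many non-adaptively chosen times.
It follows that testing whether a walk on a permutation or matrix group has mixed after exponentially many steps is in \textsf{SZK}.
\end{abstract}

\section{Introduction}
\noindent
A random walk on a group starts at the identity and, in every step, multiplies its position by an element drawn from a fixed list of generators.
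Card shuffles and walks on Cayley graphs are of this kind.
If the list has a single entry $g$, the position after $T$ steps is $g^T$, and repeated squaring finds it with $O(\log T)$ multiplications.
With two or more entries the position is random, and the obvious way to sample it takes $T$ multiplications.
The difference matters, because a matrix group can be exponentially larger than its description and a walk on it may need exponentially many steps to spread out.
This raises a basic question: \emph{can the position after $T$ steps be sampled in time polynomial in $\log|G|$ and $\log T$, for every finite group $G$?}

Two cases are well understood.
The first is that of abelian groups, where the position depends only on how often each generator is drawn.
Biswas, Pyne and Rubinfeld~\cite{BPR} exploit this in their study of \emph{local access}, the task of reporting the positions of one long walk at queried times.
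For abelian Cayley graphs of small degree they achieve polylogarithmic time per query.
For general undirected regular graphs on $n$ vertices with spectral gap $\gamma$ their bound is $\widetilde O(\sqrt n/\gamma)$, and for random regular graphs they prove a lower bound polynomial in $n$, even for non-adaptive queries.

In the second case, $T$ is so large that the walk has mixed.
Babai~\cite{Babai} showed that nearly uniform elements of any finite group can be generated with polylogarithmically many group operations.
Dixon~\cite{Dixon} improved the bound, and the product replacement algorithm~\cite{CLMNO,Pak} solves the same task.
These methods aim at the limiting distribution and do not reproduce the law of the walk at a given earlier time.
For general groups and general $T$ we know of no previous polynomial-time algorithm, even for one query and constant error.

Several neighbouring problems are intractable.
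Jerrum~\cite{Jerrum} proved that it is \textsf{PSPACE}-complete to decide whether a permutation is a product of at most $T$ given generators, with $T$ in binary.
Thus even the support of the distribution that we want to sample is hard to recognize.
For Markov chains given by circuits, testing convergence at an exponentially large time is \textsf{PSPACE}-complete~\cite{BBM}.
So is the simulation of general quadratic dynamical systems, in which a distribution is repeatedly replaced by the law of a combination of two independent samples~\cite{ARV}.

The usual ways to compress a walk do not answer the question either.
The generator of Impagliazzo, Nisan and Wigderson~\cite{INW} and the derandomized squaring of Rozenman and Vadhan~\cite{RV} save random bits, but the resulting word must still be multiplied out letter by letter.
Squaring can be alternated with sparsification~\cite{PS}, and Cayley graphs have sparsifiers with polylogarithmically many generators~\cite{HLMPZ,BKLM}.
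Those sparsifiers are computed in time polynomial in $|G|$, however, and they preserve quadratic forms or cuts, whereas we need total variation distance.

We answer the question positively.
For $d$ generators and $|G|<2^L$, one sample of the position after $T$ steps, with total variation error $\eps$, costs
\[
O(d\log T)+\widetilde O\big(L^5(\log T)^3/\eps^2\big)
\]
multiplications.
Here and below, $\widetilde O$ hides factors polylogarithmic in its argument.
More generally, after preprocessing that is polynomial in $q$ as well, we report the positions of one walk at any $q$ non-adaptively chosen times, with $O(\log T)$ multiplications each.
This is weaker than the abelian result of~\cite{BPR} in two respects: their queries may be adaptive, and their running time depends only polylogarithmically on $q/\eps$.
We do not obtain either property.

Our algorithm is a form of population dynamics~\cite{MP} in which partners are drawn without replacement.
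One round can also be read as a derandomized square whose expander has been replaced by a single random perfect matching, so that the number of generators never grows.
As in~\cite{RV}, the error of a round is bilinear in the deviations of the steps from their mean.
The difficulty is that the error is repeated exponentially often along the walk.

We control this repetition by entropy.
The link between entropy increments and the influence of a single step goes back to Kaimanovich and Vershik~\cite{KV}, see also~\cite{BDKY}.
A bound on the total influence of all steps plays a similar role for regular branching programs~\cite{BRRY}.
We further use Lindeberg's replacement method~\cite{Lindeberg} and the cube-doubling argument of Babai and Szemer\'edi~\cite{BS}.
Related counts of subset products appear in~\cite{HLMPZ}, and our use of exchangeability follows the leave-one-out analysis of leverage scores~\cite{CLMMPS}.
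The new ingredient is an $\ell^1$ perturbation bound that combines these tools with no dependence on the length of the walk.

\paragraph*{Organization of the paper}
Section~\ref{sec:walks} fixes notation.
Section~\ref{sec:algorithm} explains why two simpler approaches fail, and then gives the algorithm and the main theorem.
Section~\ref{sec:seminorms} develops the seminorms with which we measure perturbations.
Section~\ref{sec:correctness} proves the main theorem, Section~\ref{sec:consequences} derives consequences, and Section~\ref{sec:conclusion} lists what remains open.

\section{Random Walks on Groups}
\label{sec:walks}
\noindent
Throughout, $G$ is a finite group and $L$ is an integer with $|G|<2^L$.
We write $[N]=\{1,\ldots,N\}$.

We work in the group algebra $\R[G]$, whose elements are the signed measures on $G$ and whose product is convolution.
A group element is identified with its point mass.
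The norm $\|f\|=\sum_{g\in G}|f(g)|$ satisfies
\[
\|fh\|\le\|f\|\,\|h\|\quad\text{and}\quad\|gf\|=\|fg\|=\|f\|
\]
for all $f,h\in\R[G]$ and $g\in G$.
A \emph{distribution} is a non-negative element of norm 1.
The total variation distance of two distributions is $\dTV(A,B)=\frac12\|A-B\|$.
The joint law of independent samples from $A_1,\ldots,A_Q$ is $A_1\otimes\cdots\otimes A_Q\in\R[G^Q]$, and the norm is multiplicative on tensor products.

\begin{definition}[Random Walk]
Let $s_1,\ldots,s_d\in G$, with repetitions allowed, and let $\mu=\frac1d\sum_i s_i$.
The associated \emph{random walk} is $X_t=\xi_1\cdots\xi_t$, where the $\xi_i$ are independent with law $\mu$.
In particular, $X_t$ has law $\mu^t$. \hfill$\triangle$
\end{definition}

\noindent
Lazy walks and walks on directed Cayley graphs are included.
Our algorithm receives $s_1,\ldots,s_d$ and $L$, and the only operation it performs in $G$ is multiplication.

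\begin{example}[Heisenberg Group]
Let $G$ consist of the triples over $\Z/n\Z$, with
\[
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab').
\]
Take $s_1=(1,0,0)$ and $s_2=(0,1,0)$.
The first two coordinates of $X_T$ count the occurrences of $s_1$ and $s_2$.
The third counts the pairs of steps in which $s_1$ comes before $s_2$.
So the order of the steps matters, although for $T<n$ the walk is still far from uniform. \hfill$\triangle$
\end{example}

\section{Squaring a Population}
\label{sec:algorithm}
\noindent
We would like to pass from $\mu$ to $\mu^2$, $\mu^4$, and so on.
In this section we look at two obstacles and then describe an algorithm that avoids both.

\subsection{Size and Drift Issues}
\noindent
Both obstacles already occur in $\Z/n\Z$ with generators $0$ and $1$ and with $n>T$.
The walk then has a binomial law with mean $T/2$ and standard deviation $\sqrt T/2$.

\paragraph{Exact Squaring}
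The distribution $\mu^T$ has $T+1$ atoms, so it is too large to store.
We therefore represent a distribution by a \emph{population}, that is, a list $u=(u_1,\ldots,u_N)\in G^N$.
The list stands for its empirical distribution $\bar u=\frac1N\sum_a u_a$.

\paragraph{Independent Resampling}
Suppose that we form the next population from $N$ independent samples of $\bar u^2$.
After the first round, the average of the entries typically differs from the correct value 1 by about $N^{-1/2}$.
A walk of $T/2$ steps drawn from this population is then displaced by about $T/\sqrt N$.
This exceeds the true standard deviation unless $N$ is of order $T$.

\subsection{Shuffled Squaring}
\noindent
To remove the drift, we use every entry exactly once as a left factor and exactly once as a right factor.
In the example above, this doubles the average of the entries exactly.

\begin{definition}[Shuffled Squaring]
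Let $k\ge1$ and let $N$ be a multiple of $d$.
The algorithm in Table~\ref{table:algorithm} prepares populations $x_0,\ldots,x_k\in G^N$ and answers queries $\Pos(t)$ for $0\le t\le 2^k$. \hfill$\triangle$
\end{definition}

\begin{table}
\caption{The Shuffled Squaring Algorithm}
\label{table:algorithm}
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l}
\hline
\textbf{Preparation}\\
Fill $x_{0,1},\ldots,x_{0,N}$ with $N/d$ copies of each of $s_1,\ldots,s_d$.\\
For $j=1,\ldots,k$:\\
\qquad draw a uniform permutation $\sigma_j$ of $[N]$;\\
\qquad set $x_{j,a}:=x_{j-1,a}\cdot x_{j-1,\sigma_j(a)}$ for all $a\in[N]$.\\
Draw $a^*\in[N]$ uniformly.\\
\hline
\textbf{Query} $\Pos(t)$\\
If $t=2^k$, return $x_{k,a^*}$. Otherwise set $y:=1$ and $a:=a^*$.\\
For $j=k,\ldots,1$:\\
\qquad if the binary digit of $t$ with value $2^{j-1}$ is 1,\\
\qquad set $y:=y\cdot x_{j-1,a}$ and then $a:=\sigma_j(a)$.\\
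Return $y$.\\
\hline
\end{tabular}
\end{table}

\noindent
The preparation takes $kN$ multiplications and a query takes at most $k$.
Every entry $x_{j,a}$ is the value of a word $w_{j,a}$ of length $2^j$ in the generators.
These words are given by $w_{0,a}=x_{0,a}$ and
\[
w_{j,a}=w_{j-1,a}\,w_{j-1,\sigma_j(a)}.
\]
The query $\Pos(t)$ returns the product of the first $t$ letters of $w_{k,a^*}$.
All answers therefore lie on one path in the Cayley graph.
Our main result says that they have almost the right joint law.

\begin{theorem}[Correctness of Shuffled Squaring]
\label{thm:main}
Put $L'=L+2\lceil\log_2N\rceil$.
For all $t_1,\ldots,t_q\in\{0,\ldots,2^k\}$, the total variation distance between the laws of
\[
\big(\Pos(t_1),\ldots,\Pos(t_q)\big)\quad\text{and}\quad(X_{t_1},\ldots,X_{t_q})
\]
is at most
\[
33000\,k\,\sqrt{q^3\,(L')^5\,\ln(2N)/N}.
\]
In particular, the distance is at most $\eps$ for a suitable $N\le d+\widetilde O(q^3k^2L^5/\eps^2)$.
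\end{theorem}

\begin{remark}[Order of the Queries]
The times need not be known during the preparation, and they may be submitted in any order.
The only restriction is that they do not depend on earlier answers. \hfill$\triangle$
\end{remark}

\section{Smoothing Seminorms}
\label{sec:seminorms}
\noindent
One round replaces $\bar u^2$ by a distribution with much smaller support, so the two may be far apart in norm.
What matters is how much of their difference survives further steps of the walk.
The following seminorms measure this.

\begin{definition}[Smoothing Seminorms]
Fix a horizon $M\ge1$.
The \emph{forward} and \emph{backward seminorms} of a distribution $A$ are defined on $\R[G]$ by
\[
\fw f^2=\sum_{t=0}^{M-1}\|fA^t\|^2
\quad\text{and}\quad
\bw f^2=\sum_{t=0}^{M-1}\|A^tf\|^2. \tag*{$\triangle$}
\]
\end{definition}

\noindent
For $g\in G$ we have $\fw{gf}=\fw f$ and $\bw{fg}=\bw f$.
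We call these properties left and right invariance.
Reversing the order of multiplication in $G$ exchanges the two seminorms, so each statement about one has a mirror image about the other.

\subsection{The Entropy Bound}
\noindent
Our first lemma says that a typical step of a walk is close to the step distribution.
The bound does not depend on $M$.

\begin{lemma}[Entropy Bound]
\label{lem:entropy}
Let $A=\sum_\omega p_\omega y_\omega$, where $y_\omega\in G$ and $(p_\omega)$ is a probability vector.
The seminorms of $A$ satisfy
\[
\sum_\omega p_\omega\fw{y_\omega-A}^2\le2L,\qquad
\sum_\omega p_\omega\bw{y_\omega-A}^2\le2L.
\]
\end{lemma}
\begin{proof}
Let $H$ be the Shannon entropy and $\mathrm{KL}$ the relative entropy, both in nats.
The distribution $A^{t+1}$ is the mixture of the translates $y_\omega A^t$, each of which has entropy $H(A^t)$.
Hence
\[
\sum_\omega p_\omega\,\mathrm{KL}\big(y_\omega A^t\,\big\|\,A^{t+1}\big)=H(A^{t+1})-H(A^t).
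\]
Pinsker's inequality $\|P-P'\|^2\le2\,\mathrm{KL}(P\|P')$ gives
\[
\sum_\omega p_\omega\|(y_\omega-A)A^t\|^2\le2\big(H(A^{t+1})-H(A^t)\big).
\]
Summing over $t<M$ yields the bound $2H(A^M)\le2\ln|G|\le2L$.
The second inequality is the mirror image of the first.
\end{proof}

\subsection{Bilinear Perturbations}
\noindent
We need to compare several independent walks at once.
Fix exponents $M_1,\ldots,M_Q\in[M]$ and put
\begin{equation}
\label{eq:Phi}
\Phi(A)=A^{M_1}\otimes\cdots\otimes A^{M_Q}.
\end{equation}
When $A$ is perturbed by a signed measure $D$, the expansion of $\Phi(A+D)$ has a huge number of terms of both signs.
If $D$ is a sum of products, we can bound this expansion absolutely.
The left factor of each product is smoothed by the preceding steps, and the right factor by the following steps.

\begin{lemma}[Perturbation Bound]
\label{lem:perturbation}
Let $A$ and $B=A+D$ be distributions, where $D=\sum_s f_sh_s$ is a finite sum with $f_s,h_s\in\R[G]$.
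Using the seminorms of $A$, put
\[
\theta=\sum_s\bw{f_s}\fw{h_s}.
\]
There is a linear map $\Lambda_A$, depending only on $A$ and the exponents, such that
\begin{align}
\|\Phi(B)-\Phi(A)\|&\le Q\min\{2,8\theta\},\label{eq:first}\\
\|\Phi(B)-\Phi(A)-\Lambda_A(D)\|&\le36\,Q^2\theta^2.\label{eq:second}
\end{align}
\end{lemma}
\begin{proof}
Consider first a single exponent $e\in[M]$.
We have $B^e=A^e+\sum_{p=1}^eS_p$, where
\[
S_p=\sum_{t_0+\cdots+t_p=e-p}A^{t_0}DA^{t_1}D\cdots DA^{t_p}.
\]
Expand the $i$th copy of $D$ with a summation index $s_i$.
Each resulting term has norm at most
\[
\|A^{t_0}f_{s_1}\|\cdot\prod_{i=1}^{p-1}\|h_{s_i}A^{t_i}f_{s_{i+1}}\|\cdot\|h_{s_p}A^{t_p}\|.
\]
Once $t_1,\ldots,t_{p-1}$ are fixed, so is $t_0+t_p$.
By Cauchy--Schwarz, the product of the two outer factors, summed over $t_0$, is at most $\bw{f_{s_1}}\fw{h_{s_p}}$.
For an inner factor, Cauchy--Schwarz gives
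\begin{align*}
\sum_{t<M}\|hA^tf\|&\le\sum_{t<M}\|hA^{\lfloor t/2\rfloor}\|\,\|A^{\lceil t/2\rceil}f\|\\
&\le2\,\fw h\bw f,
\end{align*}
since each value of $\lfloor t/2\rfloor$ or $\lceil t/2\rceil$ occurs at most twice.
Summing over $s_1,\ldots,s_p$, we obtain $\|S_p\|\le2^{p-1}\theta^p$.

If $\theta\le1/4$, the geometric series gives $\|B^e-A^e\|\le2\theta$ and $\|B^e-A^e-S_1\|\le4\theta^2$.
If $\theta>1/4$, these two norms are at most $2$ and $2+\theta$.
In both cases,
\begin{equation}
\label{eq:single}
\begin{gathered}
\|S_1\|\le\theta,\qquad\|B^e-A^e\|\le\min\{2,8\theta\},\\
\|B^e-A^e-S_1\|\le36\,\theta^2.
\end{gathered}
\end{equation}

Now write $\Phi(B)-\Phi(A)$ as a telescoping sum of $Q$ tensors.
The $l$th tensor has $B^{M_l}-A^{M_l}$ in position $l$, powers of $B$ before it, and powers of $A$ after it.
This proves~\eqref{eq:first}.
In the $l$th tensor, replace $B^{M_l}-A^{M_l}$ by the corresponding $S_1$, and then replace the $l-1$ powers of $B$ by powers of $A$.
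By~\eqref{eq:single}, this changes the tensor by at most $36\theta^2+8(l-1)\theta^2$.
The sum of the new tensors is linear in $D$, and we call it $\Lambda_A(D)$.
The total change is at most $\big(36Q+4Q(Q-1)\big)\theta^2\le36Q^2\theta^2$.
\end{proof}

\subsection{Elements Outside the Population}
\noindent
Lemma~\ref{lem:entropy} only controls elements that carry weight in $A$.
We shall also need to control a fresh element that is not yet part of the population.
This is possible because most entries of any long list are short words in the other entries, in many disjoint ways.

\begin{definition}[Dominated Positions]
Let $z_1,\ldots,z_n\in G$ and let $K\ge1$ be an integer.
A position $b\in[n]$ is \emph{$K$-dominated} if
\[
|z_b-A|^2\le\frac{16L}{K}\sum_{a\ne b}|z_a-A|^2
\]
for every $A\in\R[G]$ and every left invariant seminorm $|\cdot|$ on $\R[G]$. \hfill$\triangle$
\end{definition}

\begin{lemma}[Domination]
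\label{lem:domination}
In any list, at most $KL$ positions are not $K$-dominated.
\end{lemma}
\begin{proof}
Scan the list from left to right and select its first position.
Suppose that $a_0<\cdots<a_p$ have been selected so far.
Put $c_i=z_{a_{i-1}}^{-1}z_{a_i}$ and
\[
C=\big\{c_1^{e_1}\cdots c_p^{e_p}\;\big|\;e_1,\ldots,e_p\in\{0,1\}\big\}.
\]
Select the next scanned position $b$ if and only if $c=z_{a_p}^{-1}z_b$ lies outside $C^{-1}C$.
In that case $C$ and $Cc$ are disjoint, so the selection doubles $|C|$.
Hence $2^p\le|G|<2^L$ throughout, and the set $P$ of selected positions has at most $L$ elements.

Now take any $A$ and any left invariant seminorm.
Put $\eta_a=|z_a-A|$ and $\ell(g)=|g-1|$.
Left invariance gives
\[
\ell(g^{-1})=\ell(g),\qquad\ell(gg')\le\ell(g)+\ell(g'),
\]
and $\ell(z^{-1}z')=|z'-z|$.
If $b$ is passed over while $a_0,\ldots,a_p$ are the selected positions, then $c\in C^{-1}C$, and so
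\begin{align*}
\eta_b&\le\eta_{a_p}+\ell(c)\le\eta_{a_p}+2\sum_{i=1}^p\ell(c_i)\\
&\le\eta_{a_p}+2\sum_{i=1}^p(\eta_{a_{i-1}}+\eta_{a_i})\le4\sum_{a\in P}\eta_a.
\end{align*}
By Cauchy--Schwarz, $\eta_b^2\le16L\sum_{a\in P}\eta_a^2$ for all $b\notin P$.

Delete the selected positions and repeat the scan, until $K$ scans have been made or the list is empty.
At most $KL$ positions are deleted.
A surviving position satisfies the last inequality for $K$ disjoint sets $P$, none of which depends on $A$ or on the seminorm.
Averaging these $K$ inequalities shows that it is $K$-dominated.
\end{proof}

\section{Correctness of Shuffled Squaring}
\label{sec:correctness}
\noindent
We first show that, on average over the permutation, one round has little effect on walks of any length.
Theorem~\ref{thm:main} then follows by treating the rounds one at a time.

\subsection{One Round}

\begin{theorem}[One Round]
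\label{thm:round}
Let $u,v\in G^N$, let $\sigma$ be a uniform permutation of $[N]$, and put
\[
W_\sigma=\frac1N\sum_{a=1}^Nu_av_{\sigma(a)}.
\]
For all exponents $M_1,\ldots,M_Q\ge1$, the map $\Phi$ of~\eqref{eq:Phi} satisfies
\[
\big\|\E\,\Phi(W_\sigma)-\Phi(\bar u\bar v)\big\|\le23000\,\sqrt{Q^3L^5\ln(2N)/N}.
\]
\end{theorem}

\noindent
The idea is to reveal $\sigma$ one pair at a time and to keep the unrevealed part averaged.
Each pair causes a bilinear perturbation of mean zero, so only the second-order error in Lemma~\ref{lem:perturbation} remains.
While many entries are unmatched, Lemma~\ref{lem:entropy} makes this error small.
For the last few pairs we use Lemma~\ref{lem:domination} instead.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Take the horizon $M=\max_lM_l$ and put
\[
\rho=\sqrt{\frac{QN}{L\ln(2N)}}.
\]
The claimed bound equals $23000\,Q^2L^2/\rho$.
We may assume that it is less than 2.
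This forces $\rho>1$ and $Q\le N/16$, and hence $\rho\le N/2$.
Let $r=\lfloor\rho\rfloor$, so that $\rho/2\le r\le N/2$.

\smallskip\noindent\emph{Revealing the permutation.}
Let $(i_1,\ldots,i_N)$ and $(j_1,\ldots,j_N)$ be independent uniform orderings of $[N]$.
Define $\sigma(i_s)=j_s$, which is a uniform permutation, and put $y_s=u_{i_s}v_{j_s}$.
For $1\le m\le N$, let $I_m$ and $J_m$ be the sets of the last $m$ indices in the two orderings.
Let $\bar u_m$ and $\bar v_m$ be the averages of $u_i$ over $i\in I_m$ and of $v_j$ over $j\in J_m$.
The distribution
\begin{equation}
\label{eq:Am}
A_m=\frac1N\sum_{s\le N-m}y_s+\frac1{Nm}\sum_{i\in I_m}\sum_{j\in J_m}u_iv_j
\end{equation}
depends only on the first $N-m$ pairs $(i_s,j_s)$.
Its second summand is $\frac mN\bar u_m\bar v_m$.
We have $A_N=\bar u\bar v$ and $A_1=W_\sigma$.

Consider the seminorms of $A_m$.
For any $i\in I_m$, left invariance gives
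\[
\fw{v_j-\bar v_m}\le\fw{u_iv_j-A_m}+\fw{u_i\bar v_m-A_m}.
\]
By convexity, the square of the last term is at most the average of $\fw{u_iv_{j'}-A_m}^2$ over $j'\in J_m$.
Therefore
\begin{equation}
\label{eq:right}
\sum_{j\in J_m}\fw{v_j-\bar v_m}^2\le4\sum_{j\in J_m}\fw{u_iv_j-A_m}^2.
\end{equation}
The mirror image holds for any $j\in J_m$:
\begin{equation}
\label{eq:left}
\sum_{i\in I_m}\bw{u_i-\bar u_m}^2\le4\sum_{i\in I_m}\bw{u_iv_j-A_m}^2.
\end{equation}

\smallskip\noindent\emph{From $A_N$ to $A_r$.}
Let $m>r$ and condition on the first $N-m$ pairs.
The next pair $(i,j)$ is uniform on $I_m\times J_m$.
Put $f=u_i-\bar u_m$ and $h=v_j-\bar v_m$.
These are independent and have mean zero.
Substituting
\[
\bar u_{m-1}=\bar u_m-\frac f{m-1},\qquad\bar v_{m-1}=\bar v_m-\frac h{m-1}
\]
into~\eqref{eq:Am}, the terms linear in $f$ or $h$ cancel, and we find
\[
D:=A_{m-1}-A_m=\frac{m}{N(m-1)}\,fh.
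\]
In particular $\E D=0$, and hence $\E\Lambda_{A_m}(D)=0$.

Lemma~\ref{lem:entropy}, applied to~\eqref{eq:Am}, shows that the average of $\fw{u_iv_j-A_m}^2$ over $I_m\times J_m$ is at most $2LN/m$.
Averaging~\eqref{eq:right} over $i$ gives $\E\fw h^2\le8LN/m$.
In the same way,~\eqref{eq:left} gives $\E\bw f^2\le8LN/m$.
The parameter of Lemma~\ref{lem:perturbation} satisfies $\theta\le\frac2N\bw f\fw h$, so independence yields
\[
\E\,\theta^2\le\frac4{N^2}\Big(\frac{8LN}{m}\Big)^2=\frac{256L^2}{m^2}.
\]
We apply~\eqref{eq:second}, remove the conditioning, and sum over $m>r$:
\begin{equation}
\label{eq:phase1}
\begin{aligned}
\big\|\E\,\Phi(A_r)-\Phi(A_N)\big\|&\le\sum_{m>r}\frac{9216\,Q^2L^2}{m^2}\\
&\le\frac{18432\,Q^2L^2}{\rho}.
\end{aligned}
\end{equation}

\smallskip\noindent\emph{From $A_r$ to $W_\sigma$.}
Write $n=N-r$ and $A=A_r$, and use the seminorms of $A$.
We have
\[
W_\sigma-A=\frac1N\sum_{s>n}(u_{i_s}-\bar u_r)(v_{j_s}-\bar v_r).
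\]
To bound the corresponding $\theta$, use $\alpha\beta\le(\alpha^2+\beta^2)/2$, then~\eqref{eq:right} with $i=i_N$ and~\eqref{eq:left} with $j=j_N$.
This gives
\[
\theta\le\frac2N\sum_{s>n}\Big(\fw{u_{i_N}v_{j_s}-A}^2+\bw{u_{i_s}v_{j_N}-A}^2\Big).
\]
Given the first $n$ pairs, each of $(i_N,j_s)$ and $(i_s,j_N)$ is uniform on $I_r\times J_r$, just like $(i_{n+1},j_{n+1})$.
So $8\theta$ is bounded by a sum of $2r$ non-negative random variables, each distributed as one of
\[
Z_\rightarrow=\frac{16}N\fw{y_{n+1}-A}^2,\qquad
Z_\leftarrow=\frac{16}N\bw{y_{n+1}-A}^2.
\]

We now bound the tail of $Z_\rightarrow$.
The list $(y_1,\ldots,y_{n+1})$ is exchangeable, and being $K$-dominated does not depend on the order of a list.
By Lemma~\ref{lem:domination}, position $n+1$ fails to be $K$-dominated with probability at most $KL/(n+1)\le2KL/N$.
Suppose that it is $K$-dominated.
This property holds for all $A$ and all left invariant seminorms at once, so it applies to our random choice of them.
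Together with Lemma~\ref{lem:entropy} and~\eqref{eq:Am}, it gives
\[
Z_\rightarrow\le\frac{16}N\cdot\frac{16L}K\sum_{s\le n}\fw{y_s-A}^2\le\frac{512L^2}K.
\]
For $0<\tau\le2$, choose $K=\lceil512L^2/\tau\rceil\le1024L^2/\tau$.
Then $\Pr(Z_\rightarrow>\tau)\le2048L^3/(N\tau)$, and consequently
\begin{align*}
\E\min\{2,Z_\rightarrow\}&\le\frac1N+\int_{1/N}^2\frac{2048L^3}{N\tau}\,d\tau\\
&\le\frac{2049\,L^3\ln(2N)}N.
\end{align*}
The mirror image of this argument gives the same bound for $Z_\leftarrow$.
Since $x\mapsto\min\{2,x\}$ is subadditive on $[0,\infty)$, inequality~\eqref{eq:first} yields
\begin{equation}
\label{eq:phase2}
\begin{aligned}
\E\big\|\Phi(W_\sigma)-\Phi(A_r)\big\|&\le2rQ\cdot\frac{2049\,L^3\ln(2N)}N\\
&\le\frac{4098\,Q^2L^2}\rho.
\end{aligned}
\end{equation}
Adding~\eqref{eq:phase1} and~\eqref{eq:phase2} completes the proof.
\end{proof}

\subsection{All Rounds}
\noindent
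A query may end in the middle of one of the words $w_{j,a}$.
To answer it, one needs the index $a$ and not just the value of that word.
We record indices in two extra cyclic factors of the group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $0\le j\le k$, let $H_j$ be the concatenation of $2^{k-j}$ words $w_{j,a}$.
Their indices $a$ are uniform and independent of each other and of the permutations.
The word $H_0$ consists of $2^k$ independent steps with law $\mu$, while $H_k$ has the law of $w_{k,a^*}$.
The \emph{answers} of a word are the products of its prefixes of lengths $t_1,\ldots,t_q$.
We compare the answers of $H_{j-1}$ and $H_j$.
We may assume that all $t_l$ are positive.

Condition on $\sigma_1,\ldots,\sigma_{j-1}$, which fixes all words $w_{j-1,a}$.
Both $H_{j-1}$ and $H_j$ consist of $2^{k-j}$ \emph{blocks} of the form $w_{j-1,a}w_{j-1,b}$.
Call $(a,b)$ the \emph{label} of such a block.
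In $H_{j-1}$ the labels are independent and uniform on $[N]^2$.
In $H_j$, given $\sigma_j$, they are independent and uniform on the graph of $\sigma_j$.

Let $G'=G\times\Z/N\Z\times\Z/N\Z$, so that $|G'|<2^{L'}$, and put
\[
u_a=(x_{j-1,a},\,a,\,0),\qquad v_b=(x_{j-1,b},\,0,\,b).
\]
Assign the element $u_av_b\in G'$ to a block with label $(a,b)$.
This element determines both the label and the value of the block in $G$.

Mark the blocks that contain one of the letter positions $t_1,\ldots,t_q$, and discard everything after the last marked block.
Cut the remainder into single marked blocks and maximal runs of unmarked blocks.
This gives $Q\le2q$ pieces, whose numbers of blocks $M_1,\ldots,M_Q$ are not random.
The answers are a function of the $Q$ products of the pieces in $G'$, and it is the same function for both words.

The joint law of these products is $\Phi(\bar u\bar v)$ in $H_{j-1}$ and $\E\,\Phi(W_{\sigma_j})$ in $H_j$.
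By Theorem~\ref{thm:round} for the group $G'$, the answers of the two words have total variation distance at most
\[
\tfrac12\cdot23000\,\sqrt{8q^3(L')^5\ln(2N)/N}.
\]
This bound is uniform in the conditioning.
Summing it over $j=1,\ldots,k$ proves the first claim, as $11500\sqrt8<33000$.

Finally, $(L')^5=O(L^5+\log^5(2N))$.
Hence the distance is at most $\eps$ for all $N$ above a threshold $\widetilde O(q^3k^2L^5/\eps^2)$.
We take the first multiple of $d$ above that threshold.
\end{proof}

\section{Consequences}
\label{sec:consequences}

\subsection{Permutation and Matrix Groups}
\noindent
Theorem~\ref{thm:main} counts multiplications.
In the usual concrete representations, it gives polynomial running time.
It also covers an important class of infinite groups.

\begin{corollary}[Polynomial-Time Sampling]
\label{cor:sampling}
Suppose that the generators are permutations, invertible matrices over a finite field, or upper unitriangular integer matrices.
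Given $t_1,\ldots,t_q$ in binary, the law of $(X_{t_1},\ldots,X_{t_q})$ can be sampled with total variation error $\eps$ in time polynomial in the input length and $1/\eps$.
\end{corollary}
\begin{proof}
Let $k\ge1$ be minimal such that $T=2^k$ is at least every $t_l$.
For permutations of $n$ points we can take $L=O(n\log 2n)$.
For $n\times n$ matrices over a field with $p$ elements we can take $L=O(n^2\log p)$.
The uniform choices in Table~\ref{table:algorithm} can be made from fair coins in polynomial time, with additional error $\eps/2$.

Now let the generators be unitriangular $n\times n$ integer matrices with entries of absolute value at most $\beta$.
Write each as the identity plus a strictly upper triangular matrix.
Any product of $n$ strictly upper triangular matrices vanishes.
Hence a product of at most $T$ generators has entries of absolute value at most
\[
\sum_{i<n}(n\beta T)^i\le(2n\beta T)^n.
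\]
Such a product is determined by its reduction modulo $2(2n\beta T)^n+1$.
We run the algorithm in the unitriangular group over this residue ring, for which $L=O(n^3\log(2n\beta T))$, and lift the answers.
\end{proof}

\subsection{Testing Whether a Walk Has Mixed}
\noindent
For general Markov chains given by circuits, convergence testing with a binary time bound is \textsf{PSPACE}-complete~\cite{BBM}.
For walks on groups, it lies in the class \textsf{SZK} of problems with statistical zero-knowledge proofs.
This class is contained in $\textsf{AM}\cap\textsf{coAM}$~\cite{Fortnow,AH}.

\begin{corollary}[Convergence Testing]
The following promise problem is in \textnormal{\textsf{SZK}}.
The input consists of $T$ in binary and a list of permutations, or of invertible matrices over a finite field.
With $U$ the uniform distribution on the generated group, the task is to distinguish $\dTV(\mu^T,U)\ge3/4$ from $\dTV(\mu^T,U)\le1/4$.
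\end{corollary}
\begin{proof}
We use two published results.
First, given generators of a group of order less than $2^L$, one can sample from $U$ with any fixed positive total variation error using a number of group operations polynomial in $d$ and $L$~\cite{Babai}.
Second, given two circuits fed with uniform bits, it is in \textsf{SZK} to distinguish whether their output laws are at distance more than $2/3$ or less than $1/3$~\cite{SV}.

By Corollary~\ref{cor:sampling} and the first result, we can construct in polynomial time two circuits that sample $\mu^T$ and $U$, each with error at most $1/30$.
Their output laws are at distance at least $3/4-1/15>2/3$ in the first case and at most $1/4+1/15<1/3$ in the second.
The second result now applies.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}
\noindent
Repeated squaring extends from single group elements to random walks: a population of polynomial size, multiplied in each round by a shuffled copy of itself, tracks an exponentially long walk on any finite group.
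The analysis rests on the fact that the total influence of a step on all later positions is bounded by the entropy of the group.

Three extensions remain open.
We have not shown that the data structure withstands adaptive queries.
Its cost is polynomial in $q/\eps$, and we do not know whether a polylogarithmic dependence is possible for all groups.
Finally, we express non-uniform step probabilities by repeating generators, so the cost is polynomial in their common denominator rather than in its bit length.

\end{document}
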